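# Second Order Convergence of the Allen-Cahn Phase-Field Equation to Mean Curvature Flow Past Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Phase-field methods are used because they can follow an interface through topological changes. However, the quadratic interface error $O(\varepsilon^2|\ln\varepsilon|^2)$ of the Allen-Cahn equation has been established only while the limiting mean curvature flow is smooth. After the first singularity, the available estimates are of first order in $\varepsilon$. We prove the quadratic estimate on every finite time interval, in every dimension, and for every smooth closed initial interface carrying the standard profile: the zero set of the solution stays between two level set flows that start $O(\varepsilon^2|\ln\varepsilon|^2)$ apart. Nothing is assumed about the singularities. A shrinking sphere shows that the rate is optimal up to one factor $|\ln\varepsilon|$. The estimate also holds for two stabilized linear second order schemes under a polynomial step restriction.

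## 1. Introduction

We study the accuracy of the Allen-Cahn equation

$$\phi_t=\Delta\phi-\frac1{\varepsilon^2}f(\phi),\qquad (x,t)\in\Omega\times(0,T],\tag{1.1}$$

as a model for a moving interface. Here $f(\phi)=\phi^3-\phi$, $\varepsilon$ is the interface thickness, and $\Omega$ is a flat torus of dimension $d\ge2$. A box with Neumann boundary condition that contains the initial interface reduces to this case by reflection.

The initial interface $\Gamma_0$ is the smooth boundary of a region in $\Omega$, and $\omega_0$ is the signed distance to $\Gamma_0$, negative inside. We take $\phi(\cdot,0)=q(\omega_0/\varepsilon)$ with $q(\zeta)=\tanh(\zeta/\sqrt2)$.

As $\varepsilon\to0$ the interface moves by mean curvature, and it generally becomes singular in finite time. Evans and Spruck [13] and Chen, Giga and Goto [9] continued the motion for all times as $\Gamma_t=\{\omega(\cdot,t)=0\}$, where $\omega$ is the viscosity solution of

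$$\omega_t=|\nabla\omega|\operatorname{div}\frac{\nabla\omega}{|\nabla\omega|},\qquad\omega(\cdot,0)=\omega_0.\tag{1.2}$$

For smooth flows the approximation is well understood. Convergence was proved by Chen [8] and by de Mottoni and Schatzman [10], and a relative entropy proof was given by Fischer, Laux and Simon [15]. Bellettini and Paolini [5] obtained the interface error $O(\varepsilon^2|\ln\varepsilon|^2)$. Nochetto, Paolini and Verdi [19] obtained $O(\varepsilon^2)$ for the double obstacle potential. The constants in these estimates depend on curvature bounds for $\Gamma_t$.

Past singularities, convergence is due to Evans, Soner and Souganidis [12] and, in the varifold setting, to Ilmanen [18]. Nochetto and Verdi [20] obtained a linear rate for a discretized double obstacle problem under a nondegeneracy condition on $\omega$. The closest result to ours is that of Alfaro, Droniou and Matano [1]. They allow unprepared data, and enclose the transition layer between two level set flows that start $O(\varepsilon|\ln\varepsilon|)$ apart.

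Numerical analysis meets the same restriction. Feng and Prohl [14], and later Wang and Yu [21] for two energy stable linear second order schemes, derive error bounds polynomial in $1/\varepsilon$ from a spectrum estimate that is known for smooth interfaces. Bartels, Müller and Ortner [4] pass topological changes under a hypothesis on the principal eigenvalue. Wang and Yu also invoke the rate $O(\varepsilon^2|\ln\varepsilon|^2)$ to argue that moderate values of $\varepsilon$ suffice in practice, with the proviso that no singularity appears.

In this paper we remove that proviso. Our main result, Theorem 3.2, gives

$$\{\phi(\cdot,t)=0\}\subset\{|\omega(\cdot,t)|\le C\varepsilon^2|\ln\varepsilon|^2\},\qquad0\le t\le T,\tag{1.3}$$

with $C$ depending only on $\Gamma_0$ and $T$. To our knowledge, this is the first estimate for (1.1) beyond first order that survives singularities. It has three further features:

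1. It needs no convexity, genericity, non-fattening or spectral assumption.
2. It fails if the bound is replaced by $o(\varepsilon^2|\ln\varepsilon|)$.
3. It applies to any approximate solution with small residual, including the schemes of [21].

The barriers of [12, 1] displace the interface by about the layer width everywhere, which costs first order already at $t=0$. We displace it by about $\sqrt{R^2+b}-R$, where $b\sim\varepsilon^2|\ln\varepsilon|^2$ and $R$ is a radius on which the flow is regular. This is $O(b)$ initially, and reaches the layer width only near singularities. It produces a supersolution when $R$ satisfies the inequality that Brendle [6], refining [2, 3], found for the inscribed radius. The main geometric step is to construct a two-sided, Lipschitz regularity radius that satisfies exactly this inequality.

Three other ingredients have earlier sources. Envelopes of balls of variable radius go back to Caffarelli [7]. Profile corrections are used in [5, 19]. Passing singularities by smooth flows in one more dimension follows [13, 16].

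Section 2 constructs the radius function. Section 3 builds the barrier and proves the error estimate and the lower bound. Section 4 treats the two linear schemes, and Section 5 concludes.

## 2. A radius function for smooth mean curvature flows

We first fix notation. Let $M_t=\partial E_t\subset\mathbf R^{d+1}$, $0\le t\le T$, be a smooth embedded mean curvature flow that is the periodic lift of a closed flow in $\Omega\times\mathbf R$. Let $\nu$ be the outer normal and $A=\nabla\nu$ the second fundamental form. Its eigenvalues are $\lambda_1\ge\dots\ge\lambda_d$, with orthonormal eigenvectors $v_i$, and its trace is $H$. Points move with velocity $-H\nu$. With $\Box=\partial_t-\Delta_{M_t}$, and $A$ expressed in an evolving orthonormal frame,

$$\Box x=0,\quad\Box\nu=|A|^2\nu,\quad\Box A=|A|^2A,\quad\Box|A|^2=2|A|^4-2|\nabla A|^2.\tag{2.1}$$

The curvatures of the largest inner and outer tangent balls are

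$$\mu_\pm(x,t)=\max\Big\{0,\ \sup_{y\in M_t\setminus\{x\}}\pm\frac{2\langle x-y,\nu(x,t)\rangle}{|x-y|^2}\Big\}.\tag{2.2}$$

They are continuous, and $-\mu_-\le\lambda_i\le\mu_+$.

**Assumption 2.1.** On $M_0$ we have $\mu_\pm\le C_*$ and $|\nabla A|\le C_*$.

In this section, constants depend only on $d$, $C_*$ and $T$. In particular, they do not depend on the curvature at positive times. We use three standard facts.

* **(F1)** [11] If $|A|\le1/s$ in $B_s(x)\times[t-s^2,t]$, then $|\nabla^mA|\le C_ms^{-1-m}$ in the parabolic cylinder of half the radius.
* **(F2)** [17] The Gaussian integral $\Phi_{x,t}(t')=\int_{M_{t'}}(4\pi(t-t'))^{-d/2}e^{-|x-y|^2/4(t-t')}$ is nonincreasing in $t'<t$. Under Assumption 2.1 it follows that $|M_t\cap B_s|\le Cs^d$ for all balls of radius $s\le1$.
* **(F3)** [22] There is $\eta_0>0$ with the following property. If $\Phi_{y,t'}(t'-s^2)\le1+\eta_0$ for all $(y,t')\in B_s(x)\times[t-s^2,t]$, then $|A|\le C/s$ in the cylinder of half the radius.

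### 2.1. The inner and outer curvatures

A *lower support* of a function at a point is a smooth function that lies below it in a space-time neighborhood and agrees with it at the point. Upper supports are defined likewise. For $\varsigma\in\mathbf R$, we write $\mu\in\mathcal S(\varsigma)$ if, at each point with $t>0$, $\mu$ has a lower support $\psi$ which at that point satisfies

$$\Box\psi\le|A|^2\psi-4w\cdot\nabla\psi+2\psi|w|^2-2\varsigma A(w,w)\quad\text{for all tangent vectors }w.\tag{2.3}$$

This condition is linear in the pair $(\psi,\varsigma)$, and nonnegative constants belong to $\mathcal S(0)$.

The next lemma is essentially Brendle's inequality [6]. We give a proof because we need it without mean convexity, and also where $\mu_+=\lambda_1$.

**Lemma 2.2.** *We have $\mu_+\in\mathcal S(1)$ and $\mu_-\in\mathcal S(-1)$.*

*Proof.* Reversing $\nu$ exchanges the two claims, so we consider $\mu_+$. Where $\mu_+=0$ we have $A\le0$ and take $\psi=0$. Elsewhere it suffices to find a lower support with

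$$\Box\psi\le|A|^2\psi-\sum_{\lambda_i<\psi}\frac{2\psi_i^2}{\psi-\lambda_i},\qquad\psi_i=0\ \text{ if }\lambda_i=\psi.\tag{2.4}$$

Suppose $\mu_+>\lambda_1$. The supremum in (2.2) is attained at some $y\ne x$, where the inner ball is again tangent. Put $X=x-y$ and $\xi=X/|X|$. The reflected vectors $v_i-2\xi_i\xi$ form an orthonormal frame at $y$. Let $y$ depend on $x$ by matching normal coordinates in the two frames, let both points move with the flow, and set $\psi=2\langle X,\nu\rangle/|X|^2$. At the given point $\Box X=0$ and $\partial_iX=2\xi_i\xi$. Hence

$$\partial_i|X|^2=4|X|\xi_i,\qquad\Box|X|^2=-8\sum\xi_i^2,\qquad\Box\langle X,\nu\rangle=|A|^2\langle X,\nu\rangle-4\sum\lambda_i\xi_i^2.$$

The quotient rule gives

$$\psi_i=-\frac{2(\psi-\lambda_i)\xi_i}{|X|},\qquad\Box\psi=|A|^2\psi-\frac8{|X|^2}\sum(\psi-\lambda_i)\xi_i^2,$$

which is (2.4).

Suppose $\mu_+=\lambda_1$. Let $\gamma$ be a geodesic from $x$ in a unit direction $v$ of the top eigenspace. Then

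$$0\le\lambda_1|\gamma(s)-x|^2+2\langle\gamma(s)-x,\nu\rangle=-\tfrac13\nabla A(v,v,v)s^3+O(s^4).$$

So the symmetric tensor $\nabla A$ vanishes on that eigenspace. Extend the frame by radial parallel transport, with normal coordinates $x_i$, and put

$$\psi=\frac{A(V,V)}{|V|^2},\qquad V=v_1+x_1\sum_{\lambda_i<\lambda_1}a_iv_i.$$

By (2.1) and the Codazzi equations, $\psi_i=\nabla_iA_{11}$ and

$$\Box\psi=|A|^2\psi-4\sum a_i\psi_i+2\sum a_i^2(\lambda_1-\lambda_i).$$

The choice $a_i=\psi_i/(\lambda_1-\lambda_i)$ gives (2.4). ∎

### 2.2. The radius function

Let $r=(1+\mu_++\mu_-)^{-1}$. By linearity, $1/r\in\mathcal S(0)$. Taking $w=0$ gives $\Box(1/r)\le d/r^3$ in the support sense. The maximum principle for this inequality, and then for the evolution equation of $|\nabla A|^2$, yields $t_*>0$ such that

$$1/r+|\nabla A|\le C\qquad\text{for }t\le t_*.\tag{2.5}$$

The value of $r$ at one point does not control the flow nearby, so we introduce two quantities that take the past into account:

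$$h(x,t)=\sup\frac{2|\langle x-y,\nu(x,t)\rangle|}{|x-y|^2+C_0(t-t')},\qquad\ell(x,t)=\min\big(r(y,t')^2+|x-y|^2+C_0(t-t')\big)^{1/2}.\tag{2.6}$$

Both range over $0\le t'\le t$ and $y\in M_{t'}$, with $(y,t')\ne(x,t)$ in the first. The constant $C_0\ge2d$ depends only on $d$ and is fixed in the proof of Proposition 2.4. Note that $\ell\le r\le1$ and that $\ell$ is 1-Lipschitz in $x$.

**Lemma 2.3.** *Let Assumption 2.1 hold, and write $\ell=\ell(x,t)$.*

*(i) The set $M_t\cap B_{c\ell}(x)$ is a single graph of slope at most one. On it, $|\nabla A|$ and the Lipschitz constants of $\mu_\pm$ and $h$ are at most $C\ell^{-2}$.*

*(ii) There is a constant $\Lambda$ such that, if $\Lambda\ell\max\{1,h(x,t)\}\le1$, then every minimizer in the definition of $\ell$ has $t'<t$.*

*Proof.* (i) At points with $|x-y|^2+C_0(t-t')\le\ell^2/2$ we have $r\ge\ell/2$, so there are tangent balls of radius $\ell/2$ on both sides. We apply (F1) for $t'\ge t_*$ and (2.5) for $t'\le t_*$. It follows that, in a backward cylinder of radius $c\ell$ cut off at time zero, the flow is the graph of one function $F$ with

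$$|DF|\le1,\qquad|D^2F|+|F_t|\le C\ell^{-1},\qquad|D^3F|+|DF_t|\le C\ell^{-2}.$$

Consider the quotients defining $\mu_\pm$ and $h$. Those whose denominator is at least a fixed multiple of $\ell^2$ have gradient $O(\ell^{-2})$ in $x$, with $(y,t')$ held fixed. In the others, write the graph coordinates of $x$ and $y$ as $\xi$ and $\xi+z$. Up to sign the quotient is

$$\frac{2\big(F(\xi+z,t')-F(\xi,t)-DF(\xi,t)z\big)}{\sqrt{1+|DF(\xi,t)|^2}\,\big(|z|^2+(F(\xi+z,t')-F(\xi,t))^2+C_0(t-t')\big)}.$$

By Taylor's formula, its gradient in $\xi$ at fixed $z$ is $O(\ell^{-2})$. Taking suprema and decreasing $c$ proves (i).

(ii) Suppose that no such $\Lambda$ exists. Then there are flows $M^j$ satisfying Assumption 2.1 and points $x_j,y_j\in M^j_{t_j}$ with

$$\ell_j\to0,\qquad\ell_jh_j\to0,\qquad|y_j-x_j|\le\ell_j,\qquad r(y_j,t_j)\le\ell_j,$$

where $\ell_j$ and $h_j$ are the values at $(x_j,t_j)$. By (2.5), $t_j\ge t_*$ for large $j$. Move $(x_j,t_j)$ to the origin, make the normal there vertical, and dilate parabolically by $1/\ell_j$. On the rescaled flows,

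$$|y_{d+1}|\le\ell_jh_j\,(|y|^2+C_0|t|),\tag{2.7}$$

and $|M^j_t\cap B_s|\le Cs^{d+1}$ for $s\ge1$.

Put $t_1=1/(4C_0)$. In $B_{1/2}\times[-t_1,0]$ there are inner and outer tangent balls of radius $1/2$. Together with (2.7), this shows that there the normal is nearly vertical and each vertical line meets $M^j_t$ at most once.

For compactly supported $\varphi$,

$$\frac d{dt}\int\varphi^2\le-\frac12\int\varphi^2H^2+2\int|D\varphi|^2.$$

Hence we can choose $s_j\in[-t_1,-t_1/2]$ such that the integral of $H^2$ over $M^j_{s_j}$ stays bounded on each ball. We work at these times. Testing $\Delta y_{d+1}=-H\nu_{d+1}$ with $\varphi^2y_{d+1}$ and using (2.7) gives $\int\varphi^2(1-\nu_{d+1}^2)\to0$. For $i\le d$, the divergence theorem then gives

$$\int\partial_i\varphi=\int\nu_i(\partial_\nu\varphi+H\varphi)\to0.$$

A subsequence of the area measures therefore converges to a constant multiple of Lebesgue measure on $\{y_{d+1}=0\}$. The multiple is at most one, by the description in $B_{1/2}$.

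It follows that $\limsup_j\Phi^j_{y,t}(s_j)\le1$, locally uniformly in $y$ and uniformly in $t\in[-t_1/4,0]$. By (F1)–(F3), $M^j_0$ converges locally smoothly to the plane, with multiplicity one. So the rescaled $\mu_\pm(y_j)$ tend to zero. This means $\ell_j/r(y_j,t_j)\to0$, a contradiction. ∎

**Proposition 2.4.** *Let Assumption 2.1 hold and let $0<\vartheta\le1/8$. There is a continuous function $R$ on the flow, with $0<R\le1$ and $R\ge c(\vartheta)>0$ at $t=0$, which has the following properties.*

*(i) $R\mu_\pm\le\vartheta$, $R|A|\le\vartheta$ and $R^2|\nabla A|\le\vartheta$.*

*(ii) $|R(x,t)-R(y,t)|\le\vartheta|x-y|$ whenever $|x-y|\le8R(x,t)$.*

*(iii) At each point with $t>0$, $R$ has an upper support $\hat R$ which there satisfies*

$$\Box\hat R+|A|^2\hat R\ge\sum_i\frac{2\lambda_i\hat R_i^2}{1-\lambda_i\hat R}.\tag{2.8}$$

*Proof.* For a large constant $L\ge2$, set

$$\frac1R=\max\Big\{\mu_++\frac Lr,\ \ Lh,\ \ \frac L{\Lambda\ell}\Big\}.\tag{2.9}$$

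Let $Q$ be the denominator in the definition of $h$. As $(y,t')\to(x,t)$, the quotient equals

$$\big|A\big((x-y)^\top,(x-y)^\top\big)-2H(t-t')\big|/Q+o(1).$$

Since $C_0\ge2d$, this is eventually less than $1/r$, uniformly on the given compact flow. Such pairs do not affect (2.9), so $R$ is continuous.

The lower bound at $t=0$ follows from Assumption 2.1. We have $R\le r/L$ and $R\le\Lambda\ell/L$. By Lemma 2.3(i), the local Lipschitz constant of $R$ is at most $CLR^2\ell^{-2}\le C\Lambda^2/L$. Thus (i) and (ii) hold for large $L$.

We claim that $1/R\in\mathcal S(1)$. Where the first entry of (2.9) is maximal, this follows from $\mu_+\in\mathcal S(1)$ and $1/r\in\mathcal S(0)$.

Suppose the second entry is maximal. Then $h>1/r$, so the supremum is attained with $t'<t$, and $|A|\le\sqrt d\,h$. Freeze $(y,t')$ and take $\psi=\pm2L\langle x-y,\nu\rangle/Q$. We have

$$\Box\langle x-y,\nu\rangle=|A|^2\langle x-y,\nu\rangle-2H,\qquad\Box Q=C_0-2d.$$

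Therefore, with $C_d$ depending only on $d$,

$$|\nabla\psi|^2\le C_d\frac{\psi^2}Q,\qquad\Box\psi\le|A|^2\psi-\Big(\frac{C_0}2-C_d\Big)\frac\psi Q.\tag{2.10}$$

Suppose the third entry is maximal. Lemma 2.3(ii) gives a minimizer with $t'<t$. Freeze it and take $\psi=L\Lambda^{-1}Q^{-1/2}$, now with $Q=r(y,t')^2+|x-y|^2+C_0(t-t')$. Then (2.10) holds again.

Fix $C_0=C_0(d)$ so large that (2.10) implies $\Box\psi\le|A|^2\psi-4|\nabla\psi|^2/\psi$. Since $\lambda_1\le\psi/2$, this gives (2.3) with $\varsigma=1$ and proves the claim.

Finally, (2.3) with $\varsigma=1$ implies (2.4), and (2.4) is (2.8) for $\hat R=1/\psi$. ∎

## 3. Convergence analysis

Write $\mathcal A(v)=v_t-\Delta v+\varepsilon^{-2}f(v)$. The profile satisfies

$$q''=f(q)=-\sqrt2\,qq',\qquad f'(q)=2-3\sqrt2\,q'.$$

Put $Z=5|\ln\varepsilon|$ and $\rho=\varepsilon Z$. Cutting off the tails of $q$ gives a smooth, odd, nondecreasing function $\bar q$ with $\bar q=1$ on $[Z-1,\infty)$ and $\|\bar q-q\|_{C^m}\le C_m\varepsilon^7$.

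Let $c_2=\int\zeta^2q'^2/\int q'^2>0$. We define two correctors by $\theta_1(0)=\theta_2(0)=0$ and

$$\theta_1'=\frac1{q'^2}\int_\zeta^\infty s\,q'^2\,ds,\qquad\theta_2'=\frac1{q'^2}\int_\zeta^\infty(c_2-s^2)\,q'^2\,ds.$$

Both integrands have integral zero over $\mathbf R$. Hence $|\theta_j'|+|\theta_j''|\le C(1+|\zeta|)^j$, and

$$\theta_1''-2\sqrt2\,q\theta_1'=-\zeta,\qquad\theta_2''-2\sqrt2\,q\theta_2'=\zeta^2-c_2.\tag{3.1}$$

### 3.1. The barrier

Let $D(x,t)$ be the signed distance to $M_t$, negative in $E_t$.

**Proposition 3.1.** *Let Assumption 2.1 hold. There are $C_1$ and $\varepsilon_0$, depending only on $d,C_*,T$, with the following property. For $\varepsilon\le\varepsilon_0$ and $\delta=C_1\varepsilon^2|\ln\varepsilon|^2$, there is a continuous function $U\ge-1$ on $\Omega\times\mathbf R\times[0,T]$ such that*

$$U\le\bar q(D/\varepsilon)+2\varepsilon^3,\qquad U(\cdot,0)\ge\bar q\big((D(\cdot,0)-\delta)/\varepsilon\big)+2\varepsilon^3.\tag{3.2}$$

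*Moreover, at each point with $t>0$, $U$ has an upper support $\hat U$ with $\mathcal A(\hat U)\ge2\varepsilon$ at that point.*

*Proof.* We choose $N$ large and $\vartheta$ small, depending only on $d$. We then choose $K$ large, and finally $\varepsilon$ small. In this proof, $C$ and $O(\cdot)$ depend only on $d$. Let $R$ be given by Proposition 2.4, and write $\alpha=|A|^2$.

*Step 1: construction.* Set $b=K^2\rho^2$, $P=\sqrt{R^2+b}$ and

$$g(P)=-\frac{N\rho b}{P^2}+\frac{N\varepsilon^2}P\ln\frac P{\sqrt b},\qquad a=(Pg)'=\frac{N\rho b}{P^2}+\frac{N\varepsilon^2}P,\qquad G(R)=P+g(P).$$

We have $\rho\le P/K$ and $\ln(P/\sqrt b)\le\min\{Z,P/\sqrt b\}$. So for large $K$,

$$|g|/P+|g'|+P|g''|\le\vartheta b/P^2,\qquad|gg'|\le a/4.\tag{3.3}$$

In particular, $0\le G'\le1$ and $G\ge\max\{R,2\rho\}$.

Let $\chi$ be a fixed smooth cutoff with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $|\zeta|\le Z$, define

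$$\begin{aligned}\Theta(R,\zeta)&=\chi(R/\sqrt b)^2\big(\rho^3+\varepsilon^3\theta_1(\zeta)+\varepsilon^4P^{-1}\theta_2(\zeta)\big),\\ \mathcal G&=G(R)+\varepsilon\zeta+\alpha\,\Theta(R,\zeta)+20\varepsilon^2(T-t).\end{aligned}\tag{3.4}$$

The two corrector terms are $O(\rho^3/Z)$, so

$$0\le\Theta\le2\rho^3,\qquad P|\Theta_R|\le C\rho^{3/2}\Theta^{1/2},\qquad P^2|\Theta_{RR}|\le C\rho^3.\tag{3.5}$$

On the support of $\Theta$ we have $R\ge P/\sqrt2$, and hence $\alpha\le2\vartheta^2/P^2$. Also $\rho^3\le\rho b\le bP$. With (3.3) this gives

$$2\rho\le\frac P2\le\mathcal G\le2P,\qquad\mathcal G_R\ge0,\qquad\frac b{4P^2}\le1-\mathcal G_R\le\frac{2b}{P^2},\qquad\mathcal G_{RR}\ge\frac b{2P^3}.\tag{3.6}$$

Furthermore, $\mathcal G_\zeta=\varepsilon(1+p)$, where

$$p=\alpha\Theta_\zeta/\varepsilon,\qquad|p|+|p_\zeta|\le C\chi^2\alpha\varepsilon^2Z\le\tfrac12.\tag{3.7}$$

To each $y\in M_t$ we attach the center $c(y,t)=y-R\nu$. Let $\zeta(x,y,t)$ solve $|x-c|=\mathcal G$, with $R$ and $\alpha$ evaluated at $(y,t)$. When $|x-c|$ lies below or above the range of $\mathcal G$, we put $\zeta=-Z$ or $\zeta=Z$. Define

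$$z(x,t)=\begin{cases}\min_{y\in M_t}\zeta(x,y,t),&D(x,t)>-\rho,\\-Z,&D(x,t)\le-\rho,\end{cases}\qquad U=\bar q(z)+2\varepsilon^3.$$

If $|D|\le\rho$ and $y$ is a nearest point to $x$, then $|x-c|=|R+D|\le G+D$, so $z\le D/\varepsilon$. This proves that $z$ is continuous, and it proves the first inequality in (3.2).

Since $D(c)=-R$, we always have $D(x)\le|x-c|-R$. At $t=0$ the radius $R$ is bounded below, so

$$\mathcal G-R-\varepsilon\zeta\le3b/R+20T\varepsilon^2\le\delta$$

for a suitable $C_1$. This proves the second inequality in (3.2).

Where $|z|=Z$, the function $U$ is locally equal to $\pm1+2\varepsilon^3$, and $\mathcal A(U)\ge2\varepsilon$. It remains to treat a point $(x_0,t_0)$ with $t_0>0$ and $|z|<Z$.

*Step 2: position of the minimizer.* Let $y_0$ be a minimizer, and fix $\zeta=z(x_0,t_0)$. Then

$$F=|x_0-y+R\nu|-\mathcal G$$

is nonnegative on $M_{t_0}$ and vanishes at $y_0$. At $y_0$, write

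$$x_0=c+\sigma e,\quad|e|=1,\quad\sigma=\mathcal G,\qquad m=I-RA,\qquad\kappa=\partial_RF=e\cdot\nu-\mathcal G_R.$$

We claim that $\kappa>0$.

The gradient of $F$ in $y$ at fixed $R$ is $-me^\top-\Theta\nabla\alpha$. By minimality and Proposition 2.4(ii), its length is at most $\vartheta|\kappa|$. Also $\Theta|\nabla\alpha|\le C\vartheta b/P^2$. Therefore

$$|e^\top|\le C\vartheta\big(|\kappa|+b/P^2\big),\qquad|\kappa|\le2.\tag{3.8}$$

So $e$ is close to $\nu$ or to $-\nu$.

Suppose that $|e+\nu|\le1/2$. The inner ball at $y_0$ has radius at least $8R$, so $D(c+se)\le-R-s/2$ for $0\le s\le3R$. As $D(x_0)>-\rho\ge-\sigma/2$, we must have $\sigma>3R$.

Let $\mathcal N$ be the closed set of points $x$ having a nearest point $y\in M_{t_0}$ with $D(x)\le-R(y)$. We make three observations.

* The point $c+3Re$ lies in $\mathcal N$. Its depth is at least $5R/2$, and its nearest points lie within $8R$ of $y_0$, where the radius function is at most $2R$.
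* The point $x_0$ does not lie in $\mathcal N$. Otherwise $|x_0-c(y)|<\rho$ for some $y$, and $z=-Z$.
* Every point of $\partial\mathcal N$ is a center $c(y)$. Indeed, if $D(x)<-R(y)$ for one nearest point, then this holds for all of them, since several nearest points force $|D(x)|=1/\mu_+(y)>R(y)$ for each. The strict inequality then persists near $x$.

Hence the segment from $c+3Re$ to $x_0$ contains a center $c(y_1)$, and $|x_0-c(y_1)|\le\sigma-3R$. On the other hand, $\mathcal G(y_1)\ge\sigma-2R$, because $0\le G'\le1$ and $0\le\alpha\Theta\le R$. Thus $F(y_1)<0$, a contradiction.

So $e\cdot\nu>0$. By (3.6) and (3.8),

$$\kappa\ge\frac b{4P^2}-|e^\top|^2\ge\frac b{8P^2}-C\vartheta^2\kappa^2.$$

Since $|\kappa|\le2$, this forces $\kappa>0$.

*Step 3: an upper support.* Because $\kappa>0$, replacing $R$ by its upper support can only increase $\zeta(x,y,t)$ near $(x_0,y_0,t_0)$. We make this replacement and keep the letter $R$. Now $R$ is smooth, and at $(y_0,t_0)$ it satisfies $|\nabla R|\le\vartheta$ and (2.8). The point $y_0$ still minimizes $F$ locally, so

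$$me^\top=\kappa\nabla R-\Theta\nabla\alpha,\qquad\text{equivalently}\qquad e\cdot\nabla_ic=-\nabla_i\mathcal G.\tag{3.9}$$

Here and below, $\nabla\mathcal G$ and $\Box\mathcal G$ are taken at fixed $\zeta$.

Let $\pi$ be the orthogonal projection onto $e^\perp$. Take the polar decomposition $\pi\circ dc=WS$, where $W:T_{y_0}M\to e^\perp$ is an isometry and $S\ge0$. Since $\nabla_ic=mv_i-R_i\nu$, (3.9) gives

$$S^2=m^2+Y,\qquad Y=\nabla R\otimes\nabla R-\nabla\mathcal G\otimes\nabla\mathcal G.$$

Put $y(x)=\exp_{y_0}(W^{-1}\pi(x-x_0))$, and let this point move with the flow. Then $\hat z(x,t)=\zeta(x,y(x),t)$ is an upper support of $z$.

We differentiate the identity $|x-c|=\mathcal G$ at $(x_0,t_0)$. In the direction $e$ the point $y$ is fixed. In the directions $Wv_i$ the first derivatives of $\hat z$ vanish, and the Hessian of the Euclidean norm contributes $|Wv_i-\pi\nabla_ic|^2/\sigma$. We obtain

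$$|\nabla\hat z|=\frac1{\mathcal G_\zeta},\qquad\mathcal G_\zeta(\hat z_t-\Delta\hat z)=J+\frac{\mathcal G_{\zeta\zeta}}{\mathcal G_\zeta^2},\qquad J=-e\cdot\Box c-\Box\mathcal G-\frac{|I-S|^2}\sigma.$$

The identities for $q$ now give

$$\mathcal A\big(\bar q(\hat z)\pm2\varepsilon^3\big)=\frac{\bar q'}{\mathcal G_\zeta}(J+J_5)\pm2\varepsilon\big(2-3\sqrt2\,\bar q'\big)+O(\varepsilon^4),\tag{3.10}$$

where

$$J_5=\frac1\varepsilon\Big(\frac{p_\zeta}{(1+p)^2}-\sqrt2\,q\,\frac{2p+p^2}{1+p}\Big).$$

By (2.1), $\Box c=-(\Box R+\alpha R)\nu+2A\nabla R$. Hence $J=20\varepsilon^2+J_1+J_2+J_3+J_4$, with

$$\begin{aligned}J_1&=\kappa(\Box R+\alpha R)-2A(\nabla R,e^\top),\\J_2&=\mathcal G_{RR}|\nabla R|^2+2\Theta_R\nabla R\cdot\nabla\alpha+2\Theta|\nabla A|^2,\\J_3&=\big(R^2\alpha-|I-S|^2\big)/\sigma,\\J_4&=\alpha\big(R\mathcal G_R-R^2/\sigma-2\alpha\Theta\big).\end{aligned}$$

*Step 4: $J_1+J_2+J_3\ge0$.* Let

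$$\mathcal D=bP^{-3}|\nabla R|^2+\Theta|\nabla A|^2.$$

On the support of $\Theta$ we have $|\nabla\alpha|\le C\vartheta|\nabla A|/P$. Using $\rho^3\le bP$, we get

$$\big(\Theta+P|\Theta_R|\big)|\nabla R||\nabla\alpha|+\Theta^2|\nabla\alpha|^2\le C\vartheta P\mathcal D.\tag{3.11}$$

Insert (2.8) and (3.9) into $J_1$. The terms containing $\kappa$, which can be of size $1/R$, cancel exactly. This leaves

$$J_1\ge2\Theta A(\nabla R,m^{-1}\nabla\alpha)\ge-C\vartheta\mathcal D.$$

By (3.6) and (3.11), $J_2\ge(\tfrac12-C\vartheta)\mathcal D$.

Since $\nabla\mathcal G=\mathcal G_R\nabla R+\Theta\nabla\alpha$, the same bounds give $|Y|\le CP\mathcal D$. We also have $|Y|\le C\vartheta$. The identity $S(S-m)+(S-m)m=Y$, with $S\ge0$ and $m\ge\frac12I$, implies $|S-m|\le2|Y|$. As $I-S=RA-(S-m)$,

$$|I-S|^2\le R^2\alpha+C\vartheta|Y|.$$

So $J_3\ge-C\vartheta\mathcal D$, and the sum of the three terms is nonnegative for small $\vartheta$.

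*Step 5: $J_4+J_5\ge0$.* We have $\sigma\ge\sigma_1:=P+g+\varepsilon\zeta$ and $G'=(1+g')R/P$. Hence

$$RG'-\frac{R^2}\sigma\ge\frac{R^2}{P\sigma_1}\big(a+gg'+(1+g')\varepsilon\zeta\big).\tag{3.12}$$

If $R\le\sqrt b$, then $\Theta$ and its derivatives vanish, so $J_5=0$. In this case $a\ge N\rho/2$, and the right side of (3.12) is nonnegative for $N\ge6$.

If $R>\sqrt b$, then

$$\frac{R^2}{P\sigma_1}\ge\frac13,\qquad\frac{R^2(1+g')}{P\sigma_1}=1-\frac{\varepsilon\zeta}P+O\Big(\frac b{P^2}\Big).$$

The terms $R\alpha\Theta_R$ and $\alpha\Theta$ are $O(\rho b/P^2)$. Therefore

$$J_4\ge\alpha\Big(\frac a4+\varepsilon\zeta-\frac{\varepsilon^2\zeta^2}P-\frac{C\rho b}{P^2}\Big).$$

By (3.1) and (3.7),

$$J_5\ge\alpha\chi^2\Big(-\varepsilon\zeta+\frac{\varepsilon^2(\zeta^2-c_2)}P\Big)-\frac{C\alpha\rho b}{P^2}.$$

Where $\chi\ne1$ we have $P^2\le5b$, so the part left uncancelled by the cutoff is also $O(\alpha\rho b/P^2)$. Adding the two bounds,

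$$J_4+J_5\ge\alpha\Big(\frac a4-\frac{C\rho b}{P^2}-\frac{c_2\varepsilon^2}P\Big).$$

This is nonnegative for $N\ge4\max\{C,c_2\}$.

We have shown that $J+J_5\ge20\varepsilon^2$. Since $\mathcal G_\zeta\le2\varepsilon$ and $10>6\sqrt2$, (3.10) gives $\mathcal A(\bar q(\hat z)+2\varepsilon^3)\ge4\varepsilon-C\varepsilon^4\ge2\varepsilon$. ∎

### 3.2. The interface error estimate

We use the following facts from [13, 9]. The solution $\omega$ is 1-Lipschitz in $x$. Continuous nondecreasing functions of $\omega$ again solve the equation in (1.2), and inclusions between sublevel sets of solutions persist in time. For smooth periodic data, the equation

$$\partial_tv_j=\Delta v_j-\frac{D^2v_j(\nabla v_j,\nabla v_j)}{j^{-2}+|\nabla v_j|^2}\tag{3.13}$$

has a global smooth solution, and the graph of $jv_j$ moves by mean curvature. If the data converge uniformly as $j\to\infty$, then $v_j$ converges uniformly on $\Omega\times[0,T]$ to the level set solution with the limit data.

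**Theorem 3.2.** *There are $C_1$ and $\varepsilon_0$, depending only on $\Gamma_0\subset\Omega$ and $T$, such that the following holds for $\varepsilon\le\varepsilon_0$ and $\delta=C_1\varepsilon^2|\ln\varepsilon|^2$. Let $T'\le T$. Let $u$ be continuous on $\Omega\times[0,T']$ and, for $t>0$, of class $C^2$ in $x$ and left differentiable in $t$. Suppose that*

$$|\mathcal A(u)|\le\varepsilon,\qquad|u(\cdot,0)-q(\omega_0/\varepsilon)|\le\varepsilon^3.\tag{3.14}$$

*Then $|u|\le1+3\varepsilon^3$, and*

$$\begin{aligned}u&\le q\big((\omega+\delta)/\varepsilon\big)+3\varepsilon^3&&\text{where }\omega<-\delta,\\u&\ge q\big((\omega-\delta)/\varepsilon\big)-3\varepsilon^3&&\text{where }\omega>\delta.\end{aligned}\tag{3.15}$$

*In particular, $u\,\omega>0$ wherever $|\omega|\ge2\delta$, and the solution of (1.1) satisfies (1.3).*

*Proof.* By the symmetry $(u,\omega)\mapsto(-u,-\omega)$, it suffices to prove the upper bounds.

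Choose $s_0>0$ such that $\omega_0$ is smooth on $\{|\omega_0|\le3s_0\}$. Let $\Upsilon_j$ be odd, with $\Upsilon_j(s)=s$ for $|s|\le s_0$. To the right of $s_0$, continue the graph of $j\Upsilon_j$ by an arc of length $s_0$, and then horizontally. Along the arc, let the slope angle be $\arctan j$ times a fixed smooth decreasing cutoff of the arclength. These plane curves have uniformly bounded curvature and derivatives of curvature. Moreover, $\Upsilon_j$ is constant for $s\ge2s_0$, and it converges uniformly to the truncation at $\pm s_0$.

Let $v_j$ solve (3.13) with data $\Upsilon_j(\omega_0)$. Then $v_j$ converges uniformly to $\max\{-s_0,\min\{\omega,s_0\}\}$. Put

$$E^j_t=\{(x,x_{d+1}):\ x_{d+1}\le-j\,(v_j(x,t)+\delta)\}.$$

The boundaries form a smooth mean curvature flow. Apart from flat pieces, the initial surface is, in tubular coordinates around $\Gamma_0$, the product of $\Gamma_0$ with a congruent copy of the monotone plane curve above. So Assumption 2.1 holds with $C_*$ independent of $j$ and $\delta$. Let $C_1$ and $U_j$ be given by Proposition 3.1, and let $D_j$ be the signed distance to $\partial E^j_t$.

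For small $\varepsilon$ we have $\delta<s_0$, and $D_j(\cdot,0)\to\omega_0+\delta$ locally uniformly. Fix $\eta>0$ and set

$$\Pi=\eta\,e^{(\varepsilon^{-2}+2)t}(1+x_{d+1}^2).$$

By (3.2) and (3.14), $u<U_j+\Pi$ at $t=0$ for large $j$. If this inequality fails later, there is a first contact point, because $\Pi$ grows in $x_{d+1}$. Let $\hat U$ be the upper support of $U_j$ there. Using $f'\ge-1$, we find at that point

$$\mathcal A(u)\ge\mathcal A(\hat U)+\Pi_t-\Delta\Pi-\varepsilon^{-2}\Pi\ge2\varepsilon,$$

which contradicts (3.14). Hence

$$u\le\bar q(D_j/\varepsilon)+2\varepsilon^3+\Pi.$$

Let $\omega(x,t)<-\delta$. Since $\omega$ is 1-Lipschitz, any ball about $(x,0)$ of radius less than $|\omega(x,t)+\delta|$ lies in $E^j_t$ for large $j$. So $\limsup_jD_j((x,0),t)\le\omega(x,t)+\delta$. Letting $j\to\infty$ and then $\eta\to0$ proves the first line of (3.15). The same limit gives $u\le1+2\varepsilon^3$ everywhere. The last assertion follows from $q(\delta/\varepsilon)>3\varepsilon^3$. ∎

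The theorem measures the error by $\omega$, which is meaningful even when $\Gamma_t$ fattens. On any set where $|\omega|\ge c\operatorname{dist}(\cdot,\Gamma_t)$, it places the zeros of $u$ within distance $2\delta/c$ of $\Gamma_t$. The next two consequences need no such condition.

**Corollary 3.3.** *(i) Let $\phi^s$ solve (1.1) with data $q((\omega_0-s)/\varepsilon)$. For almost every $s\in(-s_0,s_0)$, the set where $\phi^s$ and $\omega-s$ differ in sign has measure $O(\varepsilon^2|\ln\varepsilon|^2)$ in $\Omega\times[0,T]$, with a constant depending on $s$.*

*(ii) Let $\Gamma_0$ have positive mean curvature, and let $\mathcal T(x)=\sup\{t:\omega(x,t)\le0\}$ be the arrival time of the flow at a point $x$ inside $\Gamma_0$. Then, for $t\le T$,*

$$\phi(x,t)<0\ \text{ if }t<\mathcal T(x)-C\delta,\qquad\phi(x,t)>0\ \text{ if }t>\mathcal T(x)+C\delta.$$

*The constant is the same for all $x$, including the singular points.*

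*Proof.* (i) Apply Theorem 3.2 to the interface $\{\omega_0=s\}$, whose level set function is $\omega-s$. The set in question lies in $\{|\omega-s|<2\delta\}$. Its measure is $O(\delta)$ whenever the monotone function $s\mapsto|\{\omega\le s\}|$ is differentiable at $s$.

(ii) For a short time, the surfaces parallel and close to $\Gamma_0$ move inward with speed bounded below. By the inclusion principle, the sets $\{\omega(\cdot,t)\le0\}$ decrease in $t$, and

$$\{\omega(\cdot,t+C\delta)\le0\}\subset\{\omega(\cdot,t)\le-2\delta\},\qquad\{\omega(\cdot,t+C\delta)\le2\delta\}\subset\{\omega(\cdot,t)\le0\}.$$

The claim now follows from Theorem 3.2. ∎

### 3.3. A lower bound

A logarithmic loss already occurs at the simplest singularity.

**Proposition 3.4.** *Let $\Gamma_0$ be a small sphere of fixed radius $r_0$, and let $T\ge r_0^2/(2(d-1))$. There is $c>0$ such that, for all small $\varepsilon$, some point of $\Omega\times[0,T]$ has $\phi>0$ and $\omega\le-c\,\varepsilon^2|\ln\varepsilon|$.*

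*Proof.* Let $s(t)$ solve

$$\dot s=-\frac{d-1}s-\frac{c_2\varepsilon^2}{2s^3}+20\varepsilon^2,\qquad s(0)=r_0+\varepsilon^2,$$

up to the time $t_1$ at which $s=\sqrt\varepsilon$. Define $z$, truncated at $\pm Z$, by

$$|x|=\mathcal G:=s+\varepsilon z+(d-1)\big(\varepsilon^3s^{-2}\theta_1(z)+\varepsilon^4s^{-3}\theta_2(z)\big).$$

Formula (3.10) holds with $J=-\mathcal G_t-(d-1)/\mathcal G$. Expanding $1/\mathcal G$ and using (3.1), we obtain

$$J+J_5=-\dot s-\frac{d-1}s-\frac{(d-1)c_2\varepsilon^2}{s^3}+O\Big(\frac{\rho^3}{s^4}\Big)\le-20\varepsilon^2.$$

So $\bar q(z)-2\varepsilon^3$ is a subsolution. It lies below $\phi$ at $t=0$, and hence $\phi>0$ on $|x|=s(t)+\varepsilon^2$.

On the other hand,

$$\frac d{dt}\big(s^2+2(d-1)t\big)=-\frac{c_2\varepsilon^2}{s^2}+40\varepsilon^2s,\qquad\int_0^{t_1}\frac{dt}{s^2}\ge c|\ln\varepsilon|.$$

Thus $s(t_1)^2+2(d-1)t_1\le r_0^2-c\,\varepsilon^2|\ln\varepsilon|$, and in particular $t_1<T$. Inside the evolving sphere, $\omega=(|x|^2+2(d-1)t)^{1/2}-r_0$. Any point with $t=t_1$ and $|x|=s(t_1)+\varepsilon^2$ therefore has the stated properties. ∎

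## 4. Application to the stabilized linear schemes

Let $\tau$ be the step size and $k=\tau/\varepsilon^2$. Write $\delta_t\phi^{n+1}=\phi^{n+1}-\phi^n$ and $\delta_{tt}\phi^{n+1}=\delta_t\phi^{n+1}-\delta_t\phi^n$. For (1.1), the two schemes of Wang and Yu [21] read

$$(1+S_1k^2)\,\delta_t\phi^{n+1}+\big(\beta-\tfrac12+S_2k\big)\delta_{tt}\phi^{n+1}=k\varepsilon^2\Delta\big(\phi^n+\beta\delta_t\phi^{n+1}\big)-kf\big(\phi^n+\beta\delta_t\phi^n\big).\tag{4.1}$$

The choice $\beta=1$ is the stabilized linear BDF2 scheme, and $\beta=\frac12$ is the stabilized linear Crank-Nicolson scheme. In the notation of [21], $\gamma=1/\varepsilon$, $A=S_1\varepsilon^{-3}$ and $B=S_2\varepsilon^{-1}$. We allow any fixed $S_1,S_2\ge0$, which includes their unconditionally stable choices.

Put $\mathcal F(v)=\varepsilon^2\Delta v-f(v)$ and

$$\mathcal P_s(v)=v+s\mathcal F(v)+\tfrac12s^2\mathcal F'(v)\mathcal F(v).$$

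We start from $\phi^0=\bar q(\omega_0/\varepsilon)$ and the Taylor step $\phi^1=\mathcal P_k(\phi^0)$.

**Theorem 4.1.** *Fix $p_0>7/2$. For $\varepsilon$ small enough and $\tau\le\varepsilon^{p_0}$, the solution of either scheme satisfies the conclusions of Theorem 3.2 at all times $n\tau\le T$. In particular,*

$$\{\phi^n=0\}\subset\{|\omega(\cdot,n\tau)|\le2C_1\varepsilon^2|\ln\varepsilon|^2\}.$$

*Proof.* We work in the variables $x/\varepsilon$ and $t/\varepsilon^2$, where $\varepsilon^2\Delta$ becomes $\Delta$ and the step is $k$. Let $\|\cdot\|_m$ be the $H^m$ norm. We argue by induction. Assume that $|\phi^j|\le2$ for $j\le n$, which holds for $n=1$, and that $(n+1)\tau\le T$.

*Spatial regularity.* Set $X_m^2=k\sum_{j\le n}\|\phi^j\|_m^2$. Pair (4.1) with $\delta_t\phi^{j+1}/k$ in $H^m$ and sum over $j$. For bounded $v$ we have $\|f(v)\|_m\le C_m\|v\|_m$, so

$$k\sum_{j\le n}\|\delta_t\phi^{j+1}/k\|_m^2+\max_{j\le n+1}\|\nabla\phi^j\|_m^2\le C_m(X_m^2+\varepsilon^{-d}).\tag{4.2}$$

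By the scheme, the same bound holds for $k\sum_{1\le j\le n}\|\Delta(\phi^j+\beta\delta_t\phi^{j+1})\|_m^2$. Combining this with (4.2) at level $m+2$ gives

$$X_{m+2}\le C_m\big(X_m+kX_{m+2}+\varepsilon^{-d/2}\big).$$

Since $X_0\le C\varepsilon^{-1-d/2}$, we get $X_m\le C_m\varepsilon^{-1-d/2}$ for each fixed $m$, once $k$ is small. The exponent does not depend on $m$. Interpolating between (4.2) and $|\phi^j|\le2$ therefore yields

$$\|\phi^j\|_{C^m}\le C_{m,\iota}\,\varepsilon^{-\iota}\qquad(j\le n)$$

for each fixed $m$ and $\iota>0$. We write $O^*(k^i)$ for a bound $C_{m,\iota}k^i\varepsilon^{-\iota}$ in $C^m$. Only finitely many values of $m$ are needed below.

*Consistency.* For a sequence $w^j$, put

$$\mathcal Lw^j=\big(\beta+\tfrac12+S_2k+S_1k^2-\beta k\Delta\big)w^{j+1}-\big(\beta-\tfrac12+S_2k\big)w^j.$$

The elliptic maximum principle gives

$$\max_j\|w^j\|_{C^m}\le C\Big(\|w^1\|_{C^m}+\max_j\|\mathcal Lw^j\|_{C^m}\Big).$$

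The scheme states that $\mathcal L\delta_t\phi^j=k\Delta\phi^j-kf(\phi^j+\beta\delta_t\phi^j)$. Hence $\delta_t\phi^{j+1}=O^*(k)$ for $j\le n$. Applying the estimate next to $w^{j+1}=\delta_t\phi^{j+1}-k\mathcal F(\phi^j)$ shows that this difference is $O^*(k^2)$.

By Taylor expansion, $\mathcal L$ then maps both the sequence $\delta_t\phi^{j+1}$ and the sequence $\mathcal P_k(\phi^j)-\phi^j$ to

$$k\mathcal F(\phi^j)-\beta k^2f'(\phi^j)\mathcal F(\phi^j)+O^*(k^3).$$

A third application gives $\phi^{j+1}-\mathcal P_k(\phi^j)=O^*(k^3)$ for $j\le n$.

*Conclusion.* Define

$$u(jk+s)=\mathcal P_s(\phi^j)+\frac sk\big(\phi^{j+1}-\mathcal P_k(\phi^j)\big),\qquad0\le s\le k,\quad j\le n.$$

This function is continuous, interpolates the numerical solution, and has residual $O^*(k^2)$. In the original variables,

$$|\mathcal A(u)|\le C\varepsilon^{2p_0-6-\iota}\le\varepsilon$$

if $\iota<2p_0-7$ and $\varepsilon$ is small. All constants are independent of $n$. Theorem 3.2 applies on $[0,(n+1)\tau]$. It gives $|\phi^{n+1}|\le1+3\varepsilon^3$, which closes the induction. ∎

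**Remark 4.2.** The arguments of $f$ in (4.1) stay within $o(1)$ of $[-1,1]$. So the truncation of the potential used in [21] does not change the iterates, and the energy laws proved there hold together with Theorem 4.1. No spectrum estimate is used. We do not claim that the exponent $7/2$ is optimal.

## 5. Conclusions

With the standard initial profile, the Allen-Cahn interface approximates level set mean curvature flow to order $\varepsilon^2|\ln\varepsilon|^2$ through arbitrary singularities, in any dimension. The error is measured by the level set function. The same rate holds for the time-discrete stabilized linear BDF2 and Crank-Nicolson schemes. The proof rests on a regularity radius that satisfies the inscribed radius inequality, which makes the barrier independent of all curvature bounds at positive times. The sphere gives the lower bound $\varepsilon^2|\ln\varepsilon|$. Whether the second logarithm is necessary remains open.
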